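\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\title{A uniform open image theorem over bases of any dimension in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\const}{const}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
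\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}
\parindent0em
\parskip.5em

\begin{abstract}
Consider a smooth proper family over a base of arbitrary dimension over a finitely generated field of characteristic $p$. Suppose that it has simple monodromy, is generically ordinary, and is not of Hermitian type. We show that, outside a proper closed subset, every closed point of bounded degree with infinite geometric monodromy is Galois generic, and that the $\ell$-adic Galois images at these points have bounded index. This applies to hypersurfaces of general type of dimension at least two, for every $p$. The main step is a Szpiro inequality for local systems.
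\end{abstract}

\maketitle

\section*{Introduction}

Let $\mathscr Y\to S$ be a smooth proper family over a smooth geometrically connected variety $S$, defined over an infinite finitely generated field $k$ of characteristic $p>0$. Fix $j\ge 0$ and a prime $\ell\ne p$. Write $\rho$ for the action of $\pi_1(S)$ on the $j$-th $\ell$-adic cohomology of the geometric generic fibre. A closed point $s\in S$ gives a representation $\rho_s$ of $\Gal(k(s))$. It is \emph{Galois generic} if the Zariski closures of the images of $\rho$ and $\rho_s$ have the same identity component.

B\"ockle, Gajda and Petersen \cite{bgp} showed that the set $S^\gen$ of such points is Zariski dense and does not depend on $\ell$, and that the adelic Galois image at each of them is open in the generic one. Two questions remain: how rare are the other points, and is the index of the image bounded? For points of bounded degree on a curve in characteristic zero, both are answered by the uniform open image theorem of Cadoret and Tamagawa \cite{ct}. Ambrosi \cite{ambrosi} treated rational points of curves in characteristic $p$. In higher dimension the expected answer is a conjecture, formulated over number fields in \cite{cadoret}.

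We prove the characteristic $p$ form of this conjecture, in every dimension, under the two hypotheses below. Let $\fg$ be the Lie algebra of $\rho(\pi_1(S_{\overline\Ff_pk}))$. After spreading $S$ out over a finite field, the Frobenius elements act on $\fg$, and their Newton slopes are constant on a largest dense open subset. We call these the \emph{generic slopes}, and the points of that subset \emph{ordinary}.
\begin{itemize}
\item[(H1)] The Lie algebra $\fg$ is absolutely simple.
\item[(H2)] The generic slopes on $\fg$ are integers, and at least one of them is $\ge2$.
\end{itemize}
The slopes are integers whenever the generic fibre is ordinary. The second half of (H2) then excludes only the Hermitian type, with slopes $-1,0,1$, to which abelian varieties and K3 surfaces belong.

\begin{mthm}[see Theorem~\ref{thm-curves} and Section~\ref{sec-app}]\label{main}
Assume {\rm(H1)} and {\rm(H2)}, and let $d\ge1$.
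\begin{enumerate}
\item[(a)] The closed points $s\notin S^\gen$ of degree $\le d$ for which $\rho_s(\Gal(\overline\Ff_pk(s)))$ is infinite are not Zariski dense in $S$.
\item[(b)] The index $[\rho(\pi_1(S)):\rho_s(\Gal(k(s)))]$ is bounded as $s$ runs through all ordinary points of $S^\gen$ of degree $\le d$.
\end{enumerate}
\end{mthm}

Points with finite geometric monodromy must be set aside, because fibres defined over $\overline\Ff_p$ can be dense.

\begin{mcor}\label{hyp}
Let $n\ge2$, $\delta\ge n+3$ and $d\ge1$. There are a dense open subset $U$ of the space of smooth hypersurfaces of degree $\delta$ in $\Pp^{n+1}_k$ and a constant $c$ with the following property. If $s\in U$ is a closed point of degree $\le d$ with infinite geometric monodromy on $H^n$, then the $\ell$-adic Galois image at $s$ has index at most $c$ in the generic one, and the prime-to-$p$ adelic image is open in the generic one.
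\end{mcor}

For $n=2$ all these surfaces have geometric Picard number one. The proof of Theorem~\ref{main} rests on a height inequality, whose terms are defined in Section~\ref{sec-prelim}.

\begin{mthm}[see Section~\ref{sec-height}]\label{height}
Let $(X,\tau)$ be an admissible pair of maximal variation, with $\tau$ trivial modulo $\ell^2$. Let $A$ be an ample divisor on a projective compactification of $X$. There are a dense open $U\subset X$ and a constant $c$ such that every separable curve $x\colon C\dashrightarrow X$ which meets $U$ satisfies
$$\deg x^*A\le c\,(1+g(C)+N(x)).$$
Here $N(x)$ is the number of points of $C$ at which $x^*\tau$ is ramified.
\end{mthm}

For families of curves such an inequality is due to Szpiro \cite{szpiro}. For abelian varieties in characteristic $p$ it fails, see \cite{cheng} and Remark~\ref{rem-herm}. One has instead the finiteness theorem up to $p$-power isogeny of \cite{bst}, refined in the ordinary case by Cheng \cite{cheng}. Over function fields of characteristic zero, uniform bounds for the torsion of abelian varieties were recently obtained in \cite{ly,gg}. We do not treat the Hermitian case, we do not bound the adelic index, and our constants are not effective.

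The proof has three parts. First we show that along a generic sequence of curves the Serre--Tate parameters generate, in the limit, everything of slope $\le-2$. This is a relative of Ax's theorem \cite{ax}. The principle that integrability has such consequences in high level is due to Baldi, Klingler and Ullmo \cite{bku}, and Urbanik \cite{urbanik} carried it to large primes. Next we deduce Theorem~\ref{height} with Langton's elementary modifications \cite{langton}, taking limits of heights in an ultraproduct as in the globally valued fields of Ben Yaacov and Hrushovski. Finally we show that curves with small $\ell$-adic monodromy violate Theorem~\ref{height}. For this we use sections on level covers that vanish to high order along a divisor, a method that goes back to Mumford and Nadel \cite{nadel}.

\section*{Notation}

We put $\Ff=\overline\Ff_p$. Varieties are irreducible. For a field $K\supset\Ff$ the \emph{$p$-degree} is $\dim_K\Omega^1_K$, and $\const(K)=\bigcap_mK^{p^m}$. The latter is algebraically closed if $K$ is separably closed. We often use that the Frattini subgroup of a compact $\ell$-adic Lie group is open.

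A \emph{curve} in a variety $X$ is a non-constant rational map $x\colon C\dashrightarrow X$ from a smooth projective connected curve over $\Ff$. It is \emph{separable} if $dx\neq0$. A sequence of curves is \emph{generic} if every proper closed subset of $X_\Ff$ contains only finitely many of them. Since there are only countably many closed subsets, generic sequences can be chosen by a diagonal argument. Any sequence of curves has a subsequence that is generic in some closed subvariety.

\section{Preliminaries}\label{sec-prelim}

Fix an absolutely simple Lie algebra $\fg$ over $\Qq_\ell$ and a $p$-adic valuation on $\overline\Qq\subset\overline\Qq_\ell$. Let $X$ be a smooth geometrically connected variety over a finite field, and let $\tau\colon\pi_1(X)\to\Aut(\fg)$ be continuous with $\Gamma=\tau(\pi_1(X_\Ff))$ open. The Frobenius eigenvalues on $\fg$ are algebraic by Lafforgue's theorem. Their normalised valuations are constant on a largest dense open subset $X^{\mathrm{ord}}$ (see \cite{dk,ked1}). We call $(X,\tau)$ \emph{admissible} if these generic slopes satisfy (H2).

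We enlarge the finite field whenever convenient. Choose a stable lattice in $\fg$, and let $\Gamma(m)\subset\Gamma$ be the kernel of reduction modulo $\ell^m$. Then $\Gamma(2)$ is a torsion-free pro-$\ell$ group. The \emph{monodromy group} of an $\Ff$-variety $Y$ mapping to $X$ is the image of $\Gal(\Ff(Y))$ in $\Gamma$.

\begin{lemm}\label{lem-group}
\begin{enumerate}
\item[(a)] A closed subgroup of $\Gamma$ that is normalised by an open subgroup is open or trivial.
\item[(b)] Let $H\subset\Gamma$ be a closed subgroup which is not open, and let $1\ne g\in\Gamma$. Then $\{\gamma:\gamma^{-1}g\gamma\in H\}$ has Haar measure zero.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) Its Lie algebra is an ideal of $\fg$. If that is zero, the subgroup is finite, so it centralises an open subgroup and acts trivially on $\fg$.

(b) The set is locally cut out by analytic equations. If it had positive measure, it would have an interior point. Then $H$ would contain all $\Gamma(m)$-conjugates of some conjugate of $g$, for some $m$. This contradicts (a).
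\end{proof}

Let $x\in X(\Omega)$ be a field-valued point over the generic point of $X_\Ff$, and let $F\subset\Omega$ be an algebraically closed subfield. An open part of the closure of $x$ in $X_F$ spreads out to a family $Z\subset X\times B$. We may take $Z\to B$ smooth with geometrically connected fibres, and $Z$ dominates $X$.

\begin{lemm}\label{lem-family}
The group $\Gamma'=\tau(\Gal(F(x)))$ is trivial or open. In the first case $\tau|Z$ is pulled back from $B$. In the second case the fibres $Z_b$, for $b$ in a dense open subset of $B(\Ff)$, have monodromy group $\Gamma'$ up to conjugation.
\end{lemm}

\begin{proof}
The group $\Gamma'$ is normal in the monodromy group of $Z$, which is open. So Lemma~\ref{lem-group}(a) applies, and the first case is clear. In the second case replace $B$ by a finite cover so that $Z$ has monodromy group $\Gamma'$. The cover of $Z$ given by the Frattini quotient of $\Gamma'$ has geometrically connected generic fibre over $B$. Hence its general fibres are connected.
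\end{proof}

We say that $(X,\tau)$ has \emph{maximal variation} if $\Gamma'$ is open whenever $x\notin X(F)$. For a dominant generically finite map $X'\to X$, this holds for $X'$ if and only if it holds for $X$.

The next theorem collects the results on $F$-isocrystals that we use.

\begin{thm}[Abe, D'Addezio, Drinfeld, Kedlaya]\label{thm-cris}
Let $(X,\tau)$ be admissible, with $X=X^{\mathrm{ord}}$ and $\tau$ trivial modulo $\ell^2$. There are a finite extension $L/\Qq_p$ and an overconvergent $F$-isocrystal $M$ of absolutely simple $L$-Lie algebras on $X$, with the same Frobenius polynomials as $\fg$, such that the following hold.
\begin{enumerate}
\item[(a)] As a convergent $F$-isocrystal, $M$ has a slope filtration $(M_{\le i})_{i\in\Zz}$. Up to Tate twists, the graded pieces correspond to $p$-adic local systems $\ft_i$. Their sum $\ft$ is a graded Lie algebra, and $\ft_{<0}$ is generated by $\ft_{-1}$.
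\item[(b)] Let $Y\to X$ be a smooth $\Ff$-variety with open monodromy group. Then the Lie algebra of the monodromy group of the convergent isocrystal $M|Y$ spans the fibre of $M_{\le0}$ over $L$.
\item[(c)] For a curve $x\colon C\dashrightarrow X$, the pull-back $x^*M$ extends to a logarithmic $F$-isocrystal on $C$ with poles only at the $N(x)$ points where $x^*\tau$ is ramified.
\end{enumerate}
\end{thm}

\begin{proof}
The companion $M$ exists by \cite{ked2}. The Zariski closure of the image of $\tau$ is the connected adjoint group of $\fg$. Semisimple companions have the same component group, and their identity components and tautological representations agree over an algebraically closed field \cite{dad1}. This gives the bracket on $M$. It also shows that the overconvergent monodromy group of $M|Y$ in (b) is the whole adjoint group. By the parabolicity theorem \cite[Thm.~1.1.1]{dad2}, the convergent monodromy group is the stabiliser of the slope filtration in the overconvergent one. This proves (b).

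Consecutive generic slopes of an irreducible object differ by at most $1$ \cite[Thm.~1.1.5]{dk}. Apply this to the representations whose highest weight is a multiple of a fundamental weight. It follows that all simple roots have degree $0$ or $1$, which proves (a).

Since $\tau$ is trivial modulo $\ell^2$, the local monodromy of $x^*\tau$ is unipotent. Unipotence and triviality of local monodromy pass to companions on curves \cite{abe,ked1}, and an isocrystal with unipotent local monodromy has a logarithmic extension \cite{kedss}. This proves (c).
\end{proof}

\section{Kummer classes}

In this section $K$ and $K'$ denote separably closed extensions of $\Ff$ of finite $p$-degree. Put $\wh K=\varprojlim K^\times/K^{\times p^m}$, a torsion-free $\Zz_p$-module written additively, and $\wh K_\Qq=\wh K\otimes\Qq$. The map $\dlog$ embeds $\wh K/p$ into $\Omega^1_K$. Applying the Cartier operator to a shortest relation gives:
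\begin{equation}\label{eq-cartier}
\text{$\Ff_p$-independent forms $\dlog u$ are linearly independent over $\const(K)$.}
\end{equation}
Let $\cO$ be a Cohen ring of $K$, and let $H^i(K)=\Qq\otimes\varprojlim H^i(\Omega^\bullet_{\cO/p^m})$ be crystalline cohomology. Lifting units to $\cO$ and taking $\dlog$ defines functorial maps $\wh K_\Qq\to H^1(K)$ and $\bigwedge^2\wh K_\Qq\to H^2(K)$. We call their values \emph{symbols}.

\begin{lemm}\label{lem-symbol}
Let $i\in\{1,2\}$. An element of $\bigwedge^i\wh K$ with non-zero image in $\Omega^i_K$ has non-zero symbol. In particular $\wh K_\Qq\to H^1(K)$ is injective.
\end{lemm}

\begin{proof}
Lift a $p$-basis to $z=(z_1,\dots,z_r)$ in $\cO$, and let $\sigma$ be the Frobenius lift with $\sigma(z_j)=z_j^p$. Define $\psi(\sum_{0\le a_j<p}z^a\sigma(f_a))=f_0$. Let $\sigma$ and $\psi$ act on forms through their coefficients in the basis formed from the $\dlog z_j$. Then $\psi\sigma=1$ and $\psi d=p\,d\psi$.

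For a unit $u$ we have $\sigma(\dlog u)=\dlog u+d\big(p^{-1}\log(\sigma(u)/u^p)\big)$. So a form $\alpha$ representing a symbol satisfies $\sigma\alpha=\alpha+d\beta$ with $\beta$ integral. Applying $\psi$ gives $\psi\alpha\equiv\alpha\pmod p$. If the symbol vanishes, then $p^e\alpha$ is exact modulo $p^{e+1}$ for some $e$. Applying $\psi^{e+1}$ gives $\alpha\equiv0\pmod p$.
\end{proof}

Let $u\in\wh K\smallsetminus p\wh K$ be represented by $u_m\in K^\times$, and put $K_u=\bigcup_mK(u_m^{1/p^m})$. We use the same notation for any non-zero element of $\wh K_\Qq$, after scaling it.

\begin{lemm}\label{lem-Ku}
The $p$-degree of $K_u$ is one less than that of $K$. If $w\in\wh K$ becomes zero over $K_u$, then:
\begin{enumerate}
\item[(a)] $w_m\in K^{p^m}(u_m)$ for all $m$, and $K_w=K_u$ if $w\neq0$;
\item[(b)] $u\wedge w$ has symbol zero;
\item[(c)] $\dlog w=c\dlog u$ with $c\in\const(K_u)$;
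\item[(d)] if $\const(K_u)=\const(K)$, then $w\in\Zz_pu$.
\end{enumerate}
\end{lemm}

\begin{proof}
Complete $u_1$ to a $p$-basis $(u_1,y)$. Then every $(u_m,y)$ is a $p$-basis of $K$, and $y$ is one of $K_u$. The monomials in $y$ with exponents $<p^m$ form a basis of $K$ over $K^{p^m}(u_m)$, and also of $K_u$ over $K_u^{p^m}$. Hence $K\cap K_u^{p^m}=K^{p^m}(u_m)$. This gives the first half of (a), and the second follows by comparing degrees.

By (a) we can lift $w_m$ to a polynomial in a lift of $u_m$ whose coefficients are $p^m$-th powers. The wedge product of the differentials of these lifts vanishes modulo $p^m$, which gives (b). The element $c=(u_m/w_m)\,\partial w_m/\partial u_m$ lies in $K^{p^m}(u_m)$ and does not depend on $m$, which gives (c). In (d) we get $c\in\Ff_p$ from \eqref{eq-cartier}. So $w$ is congruent to a multiple of $u$ modulo $p\wh K$. Subtract, divide by $p$ and repeat.
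\end{proof}

\begin{prop}\label{prop-ax}
Let $K\subset K'$, and let $J$ be the kernel of $\wh K_\Qq\to\wh K'_\Qq$. Suppose that $\xi\in J\wedge\wh K_\Qq$ has symbol zero.
\begin{enumerate}
\item[(a)] Then $\xi\in\bigwedge^2J$.
\item[(b)] If $\const(K')\subset K$, then $\xi=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Suppose not. Write $\xi=\xi_0+\sum u_i\wedge r_i$, where $\xi_0\in\bigwedge^2J$, the $u_i\in J$ are not all zero, and the $r_i$ are linearly independent in $\wh K'_\Qq$. Among the purely inseparable extensions of $K$ in $K'$ over which some $u_i$ is non-zero, choose one of least $p$-degree. Replace $K$ by it, and let $u\in\wh K\smallsetminus p\wh K$ be a multiple of a non-zero $u_i$.

For $0\ne w\in J$ we have $K_w\subset K'$. By minimality $u$ becomes zero over $K_w$, so $K_w=K_u$. Thus all of $J$ becomes zero over each such $K_w$, and $\xi_0$ has symbol zero by Lemma~\ref{lem-Ku}(b).

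The span of the $r_i$ meets $\wh{K_u}$ in a finitely generated $\Zz_p$-module. After replacing $K$ by some $K(u_m^{1/p^m})$, and $u$ by $u/p^m$, this module comes from $\wh K$. After changing basis and scaling $\xi$, we may therefore assume that the $r_i\in\wh K$ are independent in $\wh{K_u}/p$, and that the $u_i\in\wh K$ are not all divisible by $p$. By Lemma~\ref{lem-Ku}(c),
$$\sum\dlog u_i\wedge\dlog r_i=\dlog u\wedge\sum c_i\dlog r_i,$$
with $c_i\in\const(K_u)$ not all zero. By \eqref{eq-cartier} the last sum is non-zero in $\Omega^1_{K_u}$, where $\dlog u$ vanishes. So the right hand side is non-zero. This contradicts Lemma~\ref{lem-symbol}.

(b) By (a) we can write $\xi=\sum_{i<j}c_{ij}u_i\wedge u_j$ with independent $u_i\in J$. Suppose $c_{12}\ne0$. Adjoin in turn the $p$-power roots of $u_3,u_4,\dots$, and call the result $K_1$. By Lemma~\ref{lem-Ku}(d), $u_1$ and $u_2$ remain independent over $K_1$, and the kernel for the extension $K_1\subset(K_1)_{u_1}$ is $\Qq_pu_1$. Part (a) for this extension says that $c_{12}u_1\wedge u_2=0$, a contradiction.
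\end{proof}

Now let $(X,\tau)$ and $M$ be as in Theorem~\ref{thm-cris}, with Frobenius $\varphi$ and connection $\nabla$. After shrinking $X$, each $\gr_iM$ has a free lattice on which $p^{-i}\varphi$ is bijective. Lift bases of these lattices to $M$, and multiply the lifts of slope $i$ by $p^{ei}$ with $e\gg0$. This makes the off-diagonal blocks of $\varphi^{\pm1}$ and $\nabla$ highly divisible by $p$. We obtain a crystal $\Lambda\subset M$ such that $p^{-a}\varphi$ and $p^b\varphi^{-1}$ are integral on its subquotient $\Lambda_{[a,b]}$ with slopes in $[a,b]$, for all $a\le b$.

By de Jong's theorem \cite{dj}, $(\Lambda_{[-1,0]},p\varphi)$ is the Dieudonn\'e crystal of an ordinary $p$-divisible group on $X$. Let $\nu\in\ft_0$ be the element which acts on $\ft_i$ by $i$. Evaluating the extension class of the $p$-divisible group on $\nu$ gives a class
$$q\in\Qq\otimes\varprojlim H^1_{\mathrm{fppf}}(X,T\otimes\mu_{p^m}),$$
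where $T\subset\ft_{-1}$ is the lattice given by $\Lambda$. At $x\in X(K)$ it takes a value $q(x)\in\ft_{-1}\otimes_{\Qq_p}\wh K_\Qq$. The \emph{hull} $\fh(x,K)$ is the smallest $\Qq_p$-subspace $\fh\subset\ft_{-1}$ with $q(x)\in\fh\otimes\wh K_\Qq$. We call it \emph{full} if it spans $\ft_{-1}$ over $L$.

\begin{lemm}\label{lem-hull}
Let $x\in X(K)$ and $\fh=\fh(x,K)$.
\begin{enumerate}
\item[(a)] The element $[q(x),q(x)]\in\ft_{-2}\otimes\bigwedge^2\wh K_\Qq$ has symbol zero.
\item[(b)] If $D\subset x^*M$ is a sub-$F$-isocrystal, then $\gr D\subset\ft$ is stable under $\ad\fh$.
\item[(c)] If $\const(K')\subset K\subset K'$ and $\fh'=\fh(x,K')$, then $[\fh',\fh']=[\fh,\fh]$.
\end{enumerate}
\end{lemm}

\begin{proof}
Split the slope filtration by a Lie algebra grading, so that $x^*M=\ft\otimes\cO[1/p]$. Then $\nabla=d+\ad(\omega_1+\omega_2+\cdots)$ with $\omega_i\in\ft_{-i}\otimes\Omega^1$. The class of $\omega_1$ is that of the extension over $\nu$, so up to sign it is the symbol of $q(x)$. Integrability gives $d\omega_2+\frac12[\omega_1,\omega_1]=0$, whence (a).

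For $e\in\gr_iD$, apply $\nabla$ to a lift of $e$ in $D$. This shows that $[\omega_1,e]$ lies in $\gr_{i-1}D\otimes\Omega^1$ up to an exact form. Now (b) follows from Lemma~\ref{lem-symbol}.

Let $\chi$ be a $\Qq_p$-linear form on $\ft_{-2}$ which kills $[\fh',\fh']$. Then $\chi([q(x),q(x)])$ lies in $J\wedge\wh K_\Qq$. It vanishes by (a) and Proposition~\ref{prop-ax}(b), so $\chi$ kills $[\fh,\fh]$. This proves (c).
\end{proof}

\begin{prop}\label{prop-full}
Assume that $(X,\tau)$ has maximal variation. Let $x$ and $F$ be as in Lemma~\ref{lem-family}, with $x\notin X(F)$. Then $\fh(x,F(x)^\sep)$ is full.
\end{prop}

\begin{proof}
Choose a fibre $Y=Z_b$ with open monodromy group. Let $\mathfrak k$ be the $L$-span of the hull over $\Ff(Y)^\sep$. It is a local system on $Y$. Modulo $\mathfrak k$, the torsors that make up $q$ have points over $\Ff(Y)^\sep$. Their structure groups are infinitesimal, so these points are unique and are defined over $\Ff(Y)$. They extend over $Y$ because $Y$ is normal. Hence $\nu$ lifts to a horizontal section of $M_{[-1,0]}/\mathfrak k$ on $Y$. Since $[y,\nu]=y$ for $y\in\ft_{-1}$, Theorem~\ref{thm-cris}(b) forces $\mathfrak k=\ft_{-1}$.

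It remains to see that the hull of $Y$ is contained in $\fh(x,F(x)^\sep)$. Choose a valuation ring of $F$ with residue field $\Ff$ and centre $b$, and base change $Z$ to it. Let $R$ be the strict henselisation at the generic point of $Y$. It is a normal domain with residue field $\Ff(Y)^\sep$, and its fraction field is separable algebraic over $F(x)$. Modulo $p^m$, the coordinates of $q$ are given by units of $R$. A unit that is a $p^m$-th power in $F(x)^\sep$ is one in $R$, and hence in the residue field.
\end{proof}

\section{The height inequality}\label{sec-height}

In this section we prove Theorem~\ref{height}. Suppose that it is false. Then there is a generic sequence of separable curves $x_n\colon C_n\dashrightarrow X$, of heights $h_n=\deg x_n^*A$, with
$$(1+g(C_n)+N(x_n))/h_n\longrightarrow0.$$
We shrink $X$ as in the last section and fix a non-principal ultrafilter. Limits, and statements about almost all $n$, refer to it. A real sequence $(a_n)$ is \emph{negligible} if $\lim a_n/h_n=0$, and \emph{large} if $\lim a_n/h_n\in(0,\infty]$.

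Put $K_n=\Ff(C_n)$. Let $K^*$ be the ultraproduct of the $K_n$, and $K'$ its separable closure. Both have $p$-degree one. The $x_n$ define a point $x\in X(K^*)$ over the generic point of $X_\Ff$. Put $\fh=\fh(x,K')$.

\begin{lemm}\label{lem-lie}
The space $[\fh,\fh]$ spans $\ft_{-2}\neq 0$ over $L$. For $s\ge1$, every sub-$F$-isocrystal of $x^*M_{[-s,s]}$ that has the slope $s$ also has the slope $-s$.
\end{lemm}

\begin{proof}
Let $F=\const(K')$. As the $x_n$ are separable, $x\notin X(F)$. The first claim follows from Proposition~\ref{prop-full} and Lemma~\ref{lem-hull}(c), applied to $F(x)^\sep\subset K'$.

Let $\fl=\bigoplus\fl_i$, with $\fl_i\subset\ft_{-i}$, be the $L$-Lie algebra generated by $\fh$. Then $\fl_i=\ft_{-i}$ for all $i\ge2$, by induction from
$$\ft_{-i-1}=[\ft_{-1},[\fl_1,\fl_{i-1}]]\subset[\ft_{-2},\fl_{i-1}]+[\fl_1,\ft_{-i}]\subset\fl_{i+1}.$$
If the second claim fails, Lemma~\ref{lem-hull}(b) gives $0\ne e\in\ft_s$ which is killed by every product of $2s$ elements of $\ad\fl_1$.

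For $s\ge2$, complete $e$ to an $\mathfrak{sl}_2$-triple with $f\in\ft_{-s}=\fl_s$. Then $(\ad f)^2e=-2f\ne0$, a contradiction.

For $s=1$ we get $[\ft_{-2},e]=0$. The centraliser of $\ft_{<0}$ in the simple algebra $\ft$ is its lowest graded piece, and $\ft_{-1}$ generates $\ft_{<0}$. So no non-zero element of $\ft_{-1}$ centralises $\ft_{-1}$. By the Killing form this says $[\ft_{-1},\ft_2]=\ft_1$. By symmetry $[\ft_1,\ft_{-2}]=\ft_{-1}$. Thus $e$ is orthogonal to $\ft_{-1}$, and $e=0$.
\end{proof}

Lift each $C_n$ to a smooth projective curve over $W=W(\Ff)$, and let $\cO_n$ be the resulting Cohen ring of $K_n$. At each $v\in C_n(\Ff)$ choose a coordinate $t$. Put $R_v=W[[t]]$ and $\cO_v=R_v[1/t]^\wedge$, with Frobenius lift $\sigma(t)=t^p$.

A \emph{crystal of width $w$} over $K_n$ is a $\nabla$-stable $\cO_n$-lattice $\Lambda_n$ in an $F$-isocrystal on which $\varphi$ and $V=p^w\varphi^{-1}$ are integral. A \emph{frame} is a basis of $\Lambda_n\otimes\cO_v$ for each $v$, subject to one condition: for each $m$ and all but finitely many $v$, it spans modulo $p^m$ the same $R_v$-module as a fixed basis of $\Lambda_n$. A frame defines a vector bundle $\cV_n$ on $C_n$ with generic fibre $\Lambda_n/p$.

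A sequence of framed crystals of fixed rank and width is \emph{almost regular} if the matrices of $\varphi$, $V$ and $\nabla_{d/dt}$ satisfy:
\begin{itemize}
\item[(i)] their entries lie in $R_v$ for all $v$ outside a set of negligible cardinality;
\item[(ii)] for each $m$, the sum over $v$ of their pole orders modulo $p^m$ is negligible.
\end{itemize}
This property passes to duals. The $p$-adically completed ultraproduct of the $\Lambda_n$ is a crystal over $K^*$, which we call the \emph{limit}.

Let $\cQ_n$ be the quotient bundle of $\cV_n$ by the kernel of a high power of $V$.

\begin{lemm}\label{lem-langton}
Let $(\Lambda_n)$ be almost regular of width $w$, and suppose that $\deg\cQ_n$ is not negligible. Then the limit has a sub-$F$-isocrystal which has the slope $w$ but not the slope $0$.
\end{lemm}

\begin{proof}
We drop the index $n$. All maps of bundles in this proof are rational maps whose polar divisors have negligible degree. Let $\cV^+$ be the part of the Harder--Narasimhan filtration of $\cV$ with large slopes. Every such map $\cV\to\mathcal W$ sends $\cV^+$ into $\mathcal W^+$. The Frobenius pull-back of a semistable bundle of rank $r$ has slopes in an interval of length at most $2rg(C)$ \cite{sun}. Hence $(\Fr^*\cV)^+=\Fr^*(\cV^+)$. It follows that $\cV^+$ is stable under $\varphi$ and $V$. It is stable under $\nabla$ because $\deg\Omega^1_C$ is negligible.

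Taking determinants gives two facts about a subquotient bundle $\mathcal W$. If $\varphi\colon\Fr^*\mathcal W\to\mathcal W$ is generically bijective, then $\deg\mathcal W$ is not large. If $V\colon\mathcal W\to\Fr^*\mathcal W$ is generically bijective, then $-\deg\mathcal W$ is not large. In particular $\deg\cQ$ is large.

The map $\varphi$ is nilpotent on $\cV^+$. Otherwise its stable image would generically be a non-zero quotient of some $\Fr^{a*}\cV^+$, so it would have large degree.

The map $V$ is not nilpotent on $\cV^+$. Indeed, for $a\gg0$ the map $V^a\colon\cQ\to\Fr^{a*}\cV$ sends $\cQ^+\ne0$ into $\Fr^{a*}\cV^+$, and its composite with the projection to $\Fr^{a*}\cQ$ is injective. So $\cV^+\to\cQ$ is not zero.

Define $\Lambda\subset\Lambda'\subset p^{-1}\Lambda$ by requiring that $p\Lambda'/p\Lambda$ be the generic fibre of $\cV^+$. This is a crystal of width $w$. To frame it, change the frame of $\Lambda$ over $R_v$ so that its first vectors reduce to a basis of $\cV^+$, and divide these vectors by $p$. The matrix entries change by factors $p^{\pm1}$ or $1$, so $\Lambda'$ is almost regular.

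The bundle $\cV'$ has $\cV^+$ as a quotient, compatibly with $V$. So $\cQ'$ maps onto the non-zero quotient $\cV^+/\ker V^a$, whose degree is large. On the kernel of this surjection $V$ is generically bijective. Hence $\deg\cQ'$ is large, and the construction can be repeated indefinitely.

In the limit we obtain lattices $\Lambda^{(0)}\subset\Lambda^{(1)}\subset\cdots$ over a complete discrete valuation ring. On each quotient $\Lambda^{(i+1)}/\Lambda^{(i)}$ the map $\varphi$ is nilpotent and $V$ is not. Let $D$ be the divisible part of their union. It is a sub-$F$-isocrystal, and by completeness the union is finitely generated modulo $D$. Since $\varphi$ is locally nilpotent on $D/(D\cap\Lambda^{(0)})$, the slope $0$ does not occur in $D$. On the part with slopes $<w$ the map $V$ is topologically nilpotent. So the images of the $\Lambda^{(i)}$ in the quotient of slope $w$ increase strictly, and $D$ has non-zero image in that quotient.
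\end{proof}

We regard $x_n^*\Lambda_{[a,b]}$, with Frobenius $p^{-a}\varphi$, as a crystal of width $b-a$.

\begin{lemm}\label{lem-peel}
Let $a<b$, and suppose that $(x_n^*\Lambda_{[a,b]})$ is almost regular. Let $\cU_n\subset\cV_n$ be the subbundle given by $\Lambda_{[a,a]}$, and suppose that $\deg\cU_n$ is negligible. Then, without changing $\cV_n$, there are almost regular frames whose first vectors form a basis of $x_n^*\Lambda_{[a,a]}$. In particular this subcrystal and the quotient $x_n^*\Lambda_{[a+1,b]}$ are almost regular.
\end{lemm}

\begin{proof}
Adapt the frames to $\cU_n$ by base changes over $R_v$, and write the Frobenius matrix as $\left(\begin{smallmatrix}A_1&A_2\\A_3&A_4\end{smallmatrix}\right)$. Then $A_3\equiv A_4\equiv0\pmod p$. Modulo $p$, $\det A_1$ is a non-zero rational section of $(\det\cU_n)^{1-p}$. Its degree and its poles are negligible, so its zeros are too. Therefore $A_1^{-1}$ satisfies (i) and (ii).

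The subcrystal is spanned by the columns of $\binom1Y$, where $Y\equiv0\pmod p$ and
$$Y=\big(A_3+A_4\sigma(Y)-YA_2\sigma(Y)\big)A_1^{-1}.$$
The right hand side is a $p$-adic contraction in $Y$. So $Y$ is computed modulo $p^m$ by $m$ iterations starting from $0$, and it satisfies (i) and (ii). Now change the frames by $\left(\begin{smallmatrix}1&0\\Y&1\end{smallmatrix}\right)$.
\end{proof}

An element of $K'$ is represented by functions $f_n$ on covers of $C_n$ of bounded degree. Let $K_0\subset K'$ consist of the elements for which $\deg f_n$ is negligible. This is a subfield, and it is algebraically closed in $K'$.

The field $K_0$ has $p$-degree one. To see this, choose separating functions $z_n\in K_n$ of degree at most $g(C_n)+1$. They give a $p$-basis $z$ of $K'$ which lies in $K_0$. For $f\in K_0$ the genus of $K_n(f_n)$ is negligible by Castelnuovo's inequality, so $df/dz\in K_0$. Hence the coefficients in $f=\sum_{i<p}a_i^pz^i$ lie in $K_0$.

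\begin{prop}\label{prop-small}
The class $q(x)\in\ft_{-1}\otimes\wh K'_\Qq$ comes from $\ft_{-1}\otimes\wh{K_0}_{,\Qq}$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm-cris}(c), $x_n^*M$ extends to a bundle with logarithmic connection on the generic fibre of the lifted curve. We take its poles at $t=0$. The sections lying in $x_n^*\Lambda$ form a reflexive, hence locally free, sheaf on the lifted curve. In local bases of this sheaf $\varphi$ and $V$ are regular, and $\nabla$ has at most $N(x_n)$ poles, all simple. So $(x_n^*\Lambda)$ is almost regular.

Suppose that $(x_n^*\Lambda_{[-s,s]})$ is almost regular, with $s\ge1$. By Lemmas~\ref{lem-lie} and~\ref{lem-langton}, $\deg\cQ_n$ is negligible. The Killing form makes $M_{[-s,s]}$ self-dual, so the same argument for the dual crystals shows that $\deg\cU_n$ is negligible. Apply Lemma~\ref{lem-peel} to the dual in order to remove the slope $s$, and then apply it again to remove the slope $-s$. By descending induction, $(x_n^*\Lambda_{[-1,0]})$ has almost regular frames adapted to its slope filtration.

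Let $\Sigma_n$ be the exceptional set in (i). For $v\notin\Sigma_n$ both graded pieces have Frobenius-invariant bases over $R_v$, and the connection is regular. So $T$ is unramified at $v$, and the symbol of $q(x_n)$ has residue zero there. In other words, the coordinates of $q(x_n)$ have valuation zero at $v$.

Fix $m$, and let $K_{n,m}$ be the splitting field of $T/p^m$ over $K_n$. Its degree is bounded, and we claim that its genus is negligible. At $v\in\Sigma_n$ let $\Phi$ be the Frobenius matrix of $\Lambda_{[-1,-1]}$, and let $a\ge1$ bound the pole orders of $\Phi^{\pm1}$ modulo $p^m$. Then $T/p^m$ is the set of solutions of $y=\Phi\sigma(y)$ in Witt vectors of length $m$ over $\Ff((t))^\sep$. By induction on the Witt coordinates, the equation $\sigma(y)=\Phi^{-1}y$ shows that all coordinates of solutions have valuation $\ge-O_m(a)$. The equation $y=\Phi\sigma(y)$ shows that the first non-zero coordinate vector of a non-zero solution has valuation $\le O_m(a)$. Apply the latter to differences of conjugate solutions. It follows that the ramification numbers at $v$ are $O_m(a)$, and the claim follows from (ii).

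Scale $q$ to be integral. Modulo $p^m$, a coordinate of $q(x_n)$ is represented by a function in $K_{n,m}^\times$. Its divisor has the form $D_1+p^mD_2$, where $D_1$ is supported over $\Sigma_n$ and has coefficients in $[0,p^m)$. So $\deg D_1$ and $\deg D_2$ are negligible. By Riemann--Roch, $D_2$ is linearly equivalent to a difference of effective divisors of negligible degree. Hence the coordinate has a representative of negligible degree. These representatives are compatible as $m$ varies, because $K_0$ is closed under taking $p$-th roots in $K'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{height}]
Put $K=K_0(x)^\sep\subset K'$, and let $J$ be the kernel of $\wh K_\Qq\to\wh K'_\Qq$. By Proposition~\ref{prop-small} we can write $q(x)=q_0+r$ over $K$, where $q_0$ comes from $K_0$ and $r\in\ft_{-1}\otimes J$. Since $K_0$ has $p$-degree one, $H^2(K_0)=0$. Together with Lemma~\ref{lem-hull}(a) this shows that
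$$[q(x),q(x)]-[q_0,q_0]=2[r,q_0]+[r,r]$$
has symbol zero. By Proposition~\ref{prop-ax}(a), the image of $[r,q_0]$ in $\ft_{-2}\otimes J\otimes\wh K'_\Qq$ vanishes. This means that $[\mathfrak r,\fh]=0$, where $\mathfrak r$ is the smallest subspace with $r\in\mathfrak r\otimes J$.

The sequence $h_n$ is not negligible, so $x$ is not algebraic over $K_0$. By Proposition~\ref{prop-full} its hull over $\overline{K_0}(x)^\sep$ is full. Over that field $q_0$ vanishes, so this hull is contained in $\mathfrak r$. Hence $[\ft_{-1},\fh]=0$, which contradicts Lemma~\ref{lem-lie}.
\end{proof}

\section{Uniform openness}

Throughout this section varieties are taken over $\Ff$. We begin with a variant of Siu's bigness criterion.

\begin{lemm}\label{lem-big}
Let $Z$ be a projective variety of dimension $r$, with an ample divisor $A$ and an effective Cartier divisor $D$. Let $z_n\colon C_n\to Z$ be a generic sequence of curves. For $m\ge1$ let $\pi_m\colon Y_m\to Z$ be the normalisation of $Z$ in a torsor under a finite group over an open subset, and let $E_m$ be open and closed in $\pi_m^*D$. Assume:
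\begin{enumerate}
\item[(1)] the number of components of $Y_m$ is bounded, and $(\pi_m^*A)^{r-1}\cdot E_m/\deg\pi_m\to0$;
\item[(2)] for each $m$ and all $n\gg0$, some finite cover $C_{n,m}$ of $C_n$ lifts to $Y_m$ with
$C_{n,m}\cdot E_m\ge\mu_n\deg(C_{n,m}/C_n)$, where $\mu_n\ge0$ does not depend on $m$.
\end{enumerate}
Then $\mu_n=o(\deg z_n^*A)$.
\end{lemm}

\begin{proof}
We may assume that $A$ and $A+D$ are very ample. Fix $t\ge1$. Let $Y$ be a component of $Y_m$, put $E=E_m\cap Y$, and omit $\pi_m^*$ from the notation. Since $E|_E=D|_E$,
$$h^0(Y,a(A-tE))\ge h^0(Y,aA)-\sum_{i<at}h^0(E,aA-iD)\ge h^0(Y,aA)-at\,h^0(E,a(1+t)A).$$
The coefficient of $a^r/r!$ on the right is $\deg(Y/Z)\,A^r-rt(1+t)^{r-1}A^{r-1}\cdot E$. By (1) it is positive for all $Y$ once $m$ is large. Fix such an $m$. Then a multiple of $A-tE_m$ is effective, and for $n\gg0$ no component of $C_{n,m}$ lies in its support. Hence $t\mu_n\le\deg z_n^*A$.
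\end{proof}

Let $(X,\tau)$ be admissible. Call a sequence of curves $x_n\colon C_n\dashrightarrow X$ \emph{bad} if it is generic, the $C_n$ have bounded gonality, and their monodromy groups $H_n$ satisfy $[\Gamma:H_n]\to\infty$. Infinite index is allowed.

\begin{prop}\label{prop-bad}
An admissible pair of maximal variation has no bad sequence.
\end{prop}

\begin{proof}
Suppose otherwise. Among all such pairs, choose a bad sequence of constant gonality $d$ with $d$ minimal. The maps $C_n\to\Pp^1$ of degree $d$ are separable. After removing powers of Frobenius we may assume that the $x_n$ are separable too.

We pass to subsequences without further mention. Thus we may assume that there is a closed subgroup $H$ with $H_n\Gamma(m)=H\Gamma(m)$ for each $m$ and all $n\gg0$. It is not open, since otherwise $H_n=H$ for $n\gg0$ by the Frattini argument. The heights of the $x_n$ tend to infinity. Indeed, if they were bounded, the $C_n$ would be covers of bounded degree of general members of one family dominating $X$. By Lemma~\ref{lem-family} and maximal variation, the index of $H_n$ would be bounded.

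\emph{Step 1: covers.} Let $\cT$ be the $\Gamma$-torsor on $X$ defined by $\tau$, and put $\cT_m=\cT/\Gamma(m)$. Let $C'_n\to C_n$ be a component of the pull-back of $\cT_2$. By de Jong's theorem on alterations there is a smooth projective $\wt X$, with a strict normal crossings divisor $D$ and a dominant generically finite map $\wt X\smallsetminus D\to\cT_2$.

The curves lift to $\wt X$ after extensions of bounded degree. Replace all their function fields by the fields of $p^a$-th roots, for a fixed $a$. This changes neither genera nor monodromy. We obtain separable maps
$$\wt C_n\to C'_n\to C_n\to\Pp^1$$
and lifts $\wt x_n\colon\wt C_n\to\wt X$, where $\wt C_n/\Pp^1$ is Galois with a fixed group $G$. Let $G_2\subset G_1\subset G$ be the subgroups belonging to $C'_n$ and $C_n$. Let $h_n$ be the degree of $\wt x_n$ for an ample divisor on $\wt X$.

For $\sigma\in G\smallsetminus\{1\}$ and $v\in\wt C_n$ with uniformiser $t$, put $i_v(\sigma)=\ord_v(\sigma^*t-t)$ if $\sigma v=v$, and $i_v(\sigma)=0$ otherwise. Hilbert's formula for the different gives $2g(C'_n)-2\le\sum_{\sigma\notin G_2}\sum_vi_v(\sigma)$. Heights for big divisors are comparable along a generic sequence. So Theorem~\ref{height}, applied to $C'_n\dashrightarrow\cT_2$ before taking roots, yields
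\begin{equation}\label{eq-szpiro}
h_n\le c_1\Big(1+N(\wt x_n)+\sum_{\sigma\notin G_2}\sum_vi_v(\sigma)\Big).
\end{equation}

\emph{Step 2: independence of the conjugates.} We may assume that the curves $(x_n\circ\sigma)_{\sigma\in G}$ are generic in a subvariety $W\subset X^G$. On $W$ we have local systems of Lie algebras $\fg_\sigma$, pulled back along the projections. By Goursat's lemma, two of them either have joint monodromy open in $\Gamma\times\Gamma$, or are isomorphic. In the second case the isomorphism is unique, so it respects the arithmetic structure.

The $\sigma$ with $\fg_\sigma\cong\fg_1$ form a subgroup $G'\supset G_1$. Let $W'$ be the image of $W$ in $X^{G'}$. Along the fibres of the projection $W'\to X$ at $\sigma=1$, all the $\fg_\sigma$ are constant. By maximal variation this projection is generically finite. The unique isomorphisms descend $\fg_1$ to an open subset of $W'/G'$. This gives an admissible pair of maximal variation, in which the curves $\wt C_n/G'$ form a bad sequence of gonality at most $[G:G']$. By minimality $G'=G_1$. Thus for $\sigma\notin G_1$ the joint monodromy of $\fg_1$ and $\fg_\sigma$ is open in $\Gamma\times\Gamma$.

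\emph{Step 3: blowing up.} We have $\deg\wt x_n^*D\le c_2h_n$. Fix an integer $R$. At most $c_2h_n/R$ points have multiplicity $>R$ in $\wt x_n^*D$. Blow up the strata of $D$ in order of increasing dimension, and replace $D$ by its reduced preimage. This lowers the multiplicity at every point that maps into two or more components, and raises it nowhere. After $R$ such rounds, each point of original multiplicity $\le R$ maps into at most one component. We keep the names $\wt X$ and $D$, and the old numbers $h_n$.

Let $D'\subset D$ be the union of the components with non-trivial inertia. By purity $\cT$ extends over $\wt X\smallsetminus D'$, and it is tame along $D'$. Put $j_v(\sigma)=i_v(\sigma)$ if $\wt x_n(v)\notin D'$, and $j_v(\sigma)=\max(i_v(\sigma)-1,0)$ otherwise. Let $\mu_n$ be the number of points of original multiplicity $\le R$ that map into $D'$. Then \eqref{eq-szpiro} gives
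$$h_n\le c_3\Big(1+h_n/R+\mu_n+\sum_{\sigma\notin G_2}\sum_vj_v(\sigma)\Big),$$
with $c_3$ independent of $R$. We take $R>2c_3$. For a contradiction it suffices to show that $\mu_n$ and each $\sum_vj_v(\sigma)$ are $o(h_n)$. Let $\cH_n\subset\wt x_n^*\cT$ be the $H_n$-subtorsor pulled back from $C_n$.

\emph{Step 4: the points on $D'$.} Let $D_0$ be a component of $D'$, with inertia generator $u\in\Gamma(2)$. Then $u^{R!}\ne1$. Let $Y_m$ be the normalisation of $\wt X$ in $\cT_m$. By Abhyankar's lemma the components of $Y_m$ over $D_0$ are disjoint. They are permuted transitively by $\Gamma$, and each has a conjugate of $u$ as its inertia generator. Let $E_m$ be the part of $\pi_m^*D_0$ where the $R!$-th power of this generator lies in $H\Gamma(m)$. Condition (1) of Lemma~\ref{lem-big} holds by Lemma~\ref{lem-group}(b).

Lift $\wt C_n$ to $Y_m$ by means of the image of $\cH_n$. Let $v$ be a point counted by $\mu_n$ which meets $D_0$, with multiplicity $e\le R$. At a point over $v$, the inertia group of the lifted curve is generated by the $e$-th power of the inertia generator there. It is contained in the image of $H_n$. So all points over $v$ lie on $E_m$ for $n\gg0$. Lemma~\ref{lem-big}, applied to each $D_0$, gives $\mu_n=o(h_n)$.

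\emph{Step 5: the fixed points.} Let $\sigma\notin G_2$. Let $P$ be the blow-up of $\wt X\times\wt X$ along the $D_i\times D_i$, for the components $D_i$ of $D'$. Let $\Delta\subset P$ be the strict transform of the diagonal; this is the logarithmic diagonal of \cite{ks}. Locally it is cut out by the functions $f\otimes1-1\otimes f$ and $(z_i\otimes1)/(1\otimes z_i)-1$, where $z_i$ is an equation of $D_i$. So the curve $(\wt x_n,\wt x_n\circ\sigma)$ meets $\Delta$ at $v$ with multiplicity at least $j_v(\sigma)$.

We may assume that these curves are generic in a subvariety $Z_0\subset P$. It does not lie in $\Delta$. For $\sigma\notin G_1$ this follows from Step~2, and for $\sigma\in G_1$ it holds because $\sigma$ moves the map to $\cT_2$. Let $Z$ be the blow-up of $Z_0$ along $Z_0\cap\Delta$, with exceptional divisor $D_Z$. Our curves have degree $O(h_n)$ on $Z$.

Locally $\cT_m$ is induced from a Kummer cover in the $z_i$, and $(z_i\otimes1)/(1\otimes z_i)$ has unique $\ell$-power roots which are $1$ on $\Delta$. Hence on an \'etale neighbourhood of $\Delta$, with the boundary removed, the identity extends to an isomorphism $\iota\colon\mathrm{pr}_1^*\cT_m\to\mathrm{pr}_2^*\cT_m$.

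At a point $v$ with $j_v(\sigma)>0$ this isomorphism has the following description. If $\wt x_n(v)\notin D'$, the torsor splits over $\Ff((t))$ and $\iota(y)=\sigma^*y$ for each section $y$. If $\wt x_n(v)\in D'$, it splits over some $\Ff((t^{1/e}))$ with $e$ a power of $\ell$. The same formula then holds for the extension of $\sigma$ with $\sigma^*t^{1/e}/t^{1/e}\equiv1$. In both cases $\iota$ carries the image of $\cH_n$ to that of $\sigma^*\cH_n$.

Suppose first that $\sigma\notin G_1$. Let $Y_m$ be the normalisation of $Z$ in $\mathrm{pr}_1^*\cT_m\times\mathrm{pr}_2^*\cT_m$, with tautological sections $y_1,y_2$. By Step~2 it has boundedly many components. The equation $\iota(y_1)=y_2\gamma$ defines a function $\gamma$ on $\pi_m^{-1}(D_Z)$ with values in $\Gamma/\Gamma(m)$. It is locally constant because $Y_m$ is normal. Its level sets are permuted transitively by $\Gamma\times\Gamma$. Let $E_m$ be the locus where $\gamma\in H\Gamma(m)$. As $H$ has measure zero, (1) holds. Lift the curves by $\cH_n\times\sigma^*\cH_n$. Then all points over a point $v$ with $j_v(\sigma)>0$ lie on $E_m$.

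Suppose now that $\sigma\in G_1$. Then the two torsors coincide on $Z$, and $\sigma^*\cH_n=\cH_n$. For $m\ge2$ let $Y_m$ be the normalisation of $Z$ in $\cT_m$, with tautological section $y$, and define $\gamma$ by $\iota(y)=y\gamma$. Over a connected component of $D_Z$ the values of $\gamma$ are equidistributed in one conjugacy class. These classes are compatible as $m$ varies. Let $E_m$ be the locus where $\gamma\in H\Gamma(m)$ and $\gamma\notin\Gamma(2)$. Then (1) holds by Lemma~\ref{lem-group}(b). Lift the curves by $\cH_n$. Since $\sigma\notin G_2$, it moves every section of $\cT_2$ over $\wt C_n$. So again all points over a point $v$ with $j_v(\sigma)>0$ lie on $E_m$.

In both cases Lemma~\ref{lem-big} gives $\sum_vj_v(\sigma)=o(h_n)$.
\end{proof}

\begin{thm}\label{thm-curves}
Let $(X,\tau)$ be admissible, and let $d\ge1$.
\begin{enumerate}
\item[(a)] There are a dense open $U\subset X$ and a constant $c$ such that the monodromy group of every curve of gonality $\le d$ which meets $U$ is either finite or of index at most $c$ in $\Gamma$.
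\item[(b)] The index is bounded for all curves of gonality $\le d$ which meet $X^{\mathrm{ord}}$ and have open monodromy group.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Otherwise there is a bad sequence with all $H_n$ infinite. Choose such a sequence, for any admissible pair, with $\dim X$ minimal. By Proposition~\ref{prop-bad} the pair does not have maximal variation. Lemma~\ref{lem-family} gives a family $Z\subset X\times B$ which dominates $X$ and has fibres of positive dimension over $B$, such that $\tau|Z$ comes from $B$. After cutting $B$ by general hyperplanes we may assume that $Z\to X$ is generically finite. Then $\dim B<\dim X$, and the pair on $B$ is admissible. Lift the curves to $Z$ by covers of bounded degree, and project them to $B$. They remain non-constant because their monodromy is infinite. So they form a bad sequence in $B$, which contradicts minimality.

(b) By (a) we need only consider curves contained in a component $X'$ of $X\smallsetminus U$. If $X'$ contains a curve as in (b), then it meets $X^{\mathrm{ord}}$ and has open monodromy group. So its smooth locus gives an admissible pair, and we conclude by Noetherian induction on closed subvarieties of $X$.
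\end{proof}

\section{Families of varieties}\label{sec-app}

\begin{proof}[Proof of Theorem~\ref{main}]
Spread $S$ and the family out to a smooth variety $X$ over a finite field, with a dominant map to a model $B$ of $k$. Let $\tau$ be the action of $\pi_1(X)$ on $\fg$ by conjugation. By (H1) and (H2) the pair $(X,\tau)$ is admissible. The map $\rho(\pi_1(X_\Ff))\to\Gamma$ has finite kernel. Fix a generically finite map $B\dashrightarrow\Pp^r$, of degree $d_0$.

Let $s\in S$ have degree $\le d$, and let $Y$ be a component over $\Ff$ of its closure in $X$. The map $Y\dashrightarrow\Pp^r$ has degree at most $dd_0$. Consider the cover of $Y$ given by the Frattini quotient of its monodromy group. By Bertini's irreducibility theorem, the preimage of a general line in this cover is irreducible. So the preimage of a general line in $Y$ is a curve of gonality $\le dd_0$ with the same monodromy group as $Y$. It can be chosen to meet any given open subset of $X$ that contains $s$.

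Apply Theorem~\ref{thm-curves} with gonality $dd_0$. If $s\in U$ has infinite geometric monodromy, then $\rho_s(\Gal(\Ff k(s)))$ is open in $\rho(\pi_1(S_{\Ff k}))$. Since $\Gal(\Ff k(s)/k(s))$ has index at most $d$ in $\Gal(\Ff k/k)$, the arithmetic index is at most $d$ times the geometric one. In particular $s\in S^\gen$, which proves (a). Conversely, points of $S^\gen$ have open geometric monodromy by \cite{bgp}. So (b) follows in the same way from Theorem~\ref{thm-curves}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hyp}]
By Deligne's theorem \cite[Thm.~11.4.9]{katzsarnak}, the geometric monodromy group of the primitive cohomology is the full symplectic or orthogonal group. So $\fg$ is the symmetric or the exterior square of the primitive cohomology, up to a Tate twist, and (H1) holds. The generic hypersurface is ordinary \cite{illusie}, so the slopes are integers. The slope $n$ occurs on $H^n$ with multiplicity $\binom{\delta-1}{n+1}\ge2$. Hence it also occurs on $\fg$, and (H2) holds. Let $U$ be the ordinary locus minus the closure of the set in Theorem~\ref{main}(a). Theorem~\ref{main}(b) bounds the index, and adelic openness at points of $S^\gen$ is the main theorem of \cite{bgp}.
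\end{proof}

\begin{rema}\label{rem-herm}
Theorem~\ref{height} is false without a slope $\ge2$. Let $X$ be a moduli space of abelian surfaces with level structure. It receives unramified maps from squares $Y\times Y$ of modular curves of level prime to $p$, and their images are Zariski dense. On a fixed $Y\times Y$ the graphs of the powers of Frobenius are separable and Zariski dense. They all have the same genus and the same number of ramified points, but their heights are unbounded.
\end{rema}

\begin{thebibliography}{99}

\bibitem{abe} Tomoyuki Abe. Langlands correspondence for isocrystals and the existence of crystalline companions for curves. J.\ Amer.\ Math.\ Soc.\ 31 (2018).

\bibitem{ambrosi} Emiliano Ambrosi. A uniform open image theorem for $\ell$-adic representations in positive characteristic. arXiv:1711.06132.

\bibitem{ax} James Ax. On Schanuel's conjectures. Ann.\ of Math.\ 93 (1971).

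\bibitem{bst} Benjamin Bakker, Ananth Shankar and Jacob Tsimerman. Finiteness of function field-valued points on exceptional Shimura varieties. Preprint (2025).

\bibitem{bku} Gregorio Baldi, Bruno Klingler and Emmanuel Ullmo. On the distribution of the Hodge locus. Invent.\ Math.\ 235 (2024).

\bibitem{bgp} Gebhard B\"ockle, Wojciech Gajda and Sebastian Petersen. A variational open image theorem in positive characteristic. arXiv preprint (2017).

\bibitem{cadoret} Anna Cadoret. Degeneration locus of $\Qq_p$-local systems: conjectures. Expo.\ Math.\ 41 (2023).

\bibitem{ct} Anna Cadoret and Akio Tamagawa. A uniform open image theorem for $\ell$-adic representations I, II. Duke Math.\ J.\ 161 (2012) and 162 (2013).

\bibitem{cheng} Haochen Cheng. Positivity of Hodge bundles and rigidity of modular morphisms in positive characteristic. arXiv:2612.10067.

\bibitem{dad1} Marco D'Addezio. The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals. Selecta Math.\ 26 (2020).

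\bibitem{dad2} Marco D'Addezio. Parabolicity conjecture of $F$-isocrystals. Ann.\ of Math.\ 198 (2023).

\bibitem{dk} Vladimir Drinfeld and Kiran Kedlaya. Slopes of indecomposable $F$-isocrystals. Pure Appl.\ Math.\ Q.\ 13 (2017).

\bibitem{gg} Ziyang Gao and Kaiyuan Gu. Uniformity in rational torsion and small points on abelian varieties. arXiv:2608.22285.

\bibitem{illusie} Luc Illusie. Ordinarit\'e des intersections compl\`etes g\'en\'erales. The Grothendieck Festschrift II, Birkh\"auser (1990).

\bibitem{dj} Aise Johan de Jong. Crystalline Dieudonn\'e module theory via formal and rigid geometry. Publ.\ Math.\ IH\'ES 82 (1995).

\bibitem{ks} Kazuya Kato and Takeshi Saito. Ramification theory for varieties over a perfect field. Ann.\ of Math.\ 168 (2008).

\bibitem{katzsarnak} Nicholas Katz and Peter Sarnak. Random matrices, Frobenius eigenvalues, and monodromy. Amer.\ Math.\ Soc.\ (1999).

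\bibitem{kedss} Kiran Kedlaya. Semistable reduction for overconvergent $F$-isocrystals I. Compos.\ Math.\ 143 (2007).

\bibitem{ked1} Kiran Kedlaya. \'Etale and crystalline companions, I. \'Epijournal G\'eom.\ Alg\'ebrique 6 (2022).

\bibitem{ked2} Kiran Kedlaya. \'Etale and crystalline companions, II. arXiv:2008.13053.

\bibitem{langton} Stacy Langton. Valuative criteria for families of vector bundles on algebraic varieties. Ann.\ of Math.\ 101 (1975).

\bibitem{ly} Nicole Looper and Jit Wu Yap. Uniform boundedness of small points on abelian varieties over function fields. arXiv:2603.23396.

\bibitem{nadel} Alan Nadel. The nonexistence of certain level structures on abelian varieties over complex function fields. Ann.\ of Math.\ 129 (1989).

\bibitem{sun} Xiaotao Sun. Remarks on semistability of $G$-bundles in positive characteristic. Compos.\ Math.\ 119 (1999).

\bibitem{szpiro} Lucien Szpiro. Propri\'et\'es num\'eriques du faisceau dualisant relatif. Ast\'erisque 86 (1981).

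\bibitem{urbanik} David Urbanik. Algebraic cycle loci at the integral level. arXiv preprint (2022).

\end{thebibliography}
\end{document}
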